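\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\ee{{\mathbf e}}
\def\one{{\mathbf 1}}
\def\bt{{\overline{\tau}}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
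\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\New}{New}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Secondary polyhedra of holonomic systems]{Secondary polyhedra, Gevrey series and formal Nilsson solutions of holonomic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32C38, 13N10, 33C70, 14M25, 52B20.}
\keywords{Holonomic $D$--module, Gevrey series, formal Nilsson series, initial ideals, secondary polytope.}

\begin{abstract}
We attach a lattice polyhedron in $\RR^{n+1}$ to every holonomic system in $n$ variables, regular or not. It specializes to the Newton polygon of an ordinary differential equation and to the upper part of the secondary polytope of a generic $A$--hypergeometric system. We prove that the heights of its vertices count formal Nilsson solutions, and that the exact set of Gevrey multi-orders of any such solution is a union of cells of its normal subdivision. We also determine when the Gevrey solutions along a coordinate subspace are Nilsson series.
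\end{abstract}
\maketitle

\section*{Introduction}

The series solutions of an ordinary differential operator $\sum c_{jk}x^j(x\partial)^k$ are governed by one polygon, the upper convex hull of the points $(j,k)$ with $c_{jk}\neq0$. The heights of its two ends count the formal Nilsson solutions at $0$ and $\infty$, and its horizontal edge counts the other singular points. By a theorem of Ramis \cite{Ram}, its remaining edges give the possible orders of factorial growth or decay of the coefficients. We construct the corresponding object for an arbitrary holonomic module $M=D/I$ over the Weyl algebra $D=\CC[x_1,\ldots,x_n]\<\partial_1,\ldots,\partial_n\>$.

Parts of this picture are known in several variables. If $M$ is regular, Saito, Sturmfels and Takayama \cite[Sections 2.5 and 2.6]{SST} showed that the initial ideal $\ini_{(-w,w)}(I)$ has the same rank as $I$ and that, for generic $w$, its solutions lift to a basis of convergent Nilsson series. Without regularity the rank can drop; Steiner \cite{Ste} used drops of this kind to detect irregularity. Laurent \cite{Lau} defined the slopes of $M$ along a fixed submanifold, and Laurent and Mebkhout \cite{LM} identified them with Gevrey orders in the case of a hypersurface. Kedlaya and Xiao \cite{KX}, \cite[Section 3.2]{Ked} proved that irregularity is a convex function of a monomial valuation on regions free of singularities.

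For $A$--hypergeometric systems much more is available, because triangulations organize all the directions $w$ at once. This began with the work of Gel'fand, Kapranov and Zelevinsky \cite{GKZ}, \cite{GKZbook}. The irregular case was developed in \cite{SW} for slopes, in \cite{Fer10} for Gevrey series and in \cite{DMM} for formal Nilsson solutions. Fern\'andez-Fern\'andez \cite{Fer20} then showed that Gevrey solutions along suitable coordinate subspaces are Nilsson series. For parameters that are not rank jumping, she also showed that the space of Nilsson solutions has dimension $\rank(\ini_{(-w,w)}(I))$ and is constant on the cones of a fan. Recently Okuyama \cite{Oku} expressed its dimension, for all parameters, as the length of an explicit module. These arguments rest on the toric form of the equations.

We show that this structure belongs to every holonomic system. Theorem \ref{thm:polyhedron} produces a lattice polyhedron $\Sigma(M)\subseteq\RR^n\times\RR$, which we call the \emph{secondary polyhedron} of $M$. Its top face is the Newton polytope of the singular divisor, and the heights of its vertical faces are the ranks of the initial ideals of $I$. For a generic $A$--hypergeometric system it is the upper part of a secondary polytope, see Proposition \ref{prop:GKZ}.

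Our main results describe the solutions of $M$ in terms of $\Sigma(M)$. A generic $w$ selects a vertex. The space of formal Nilsson solutions in the direction $w$ depends only on this vertex, and its dimension is the height of the vertex, see Theorem \ref{thm:dimension}. The set of Gevrey multi-orders of each solution is a convex union of cells dual to vertices, see Theorem \ref{thm:growth}. In particular, the Gevrey multi-orders of any $D$--finite power series form a closed rational polyhedron, which extends the theorem of Ramis to $n$ variables. Theorem \ref{thm:Gevrey} gives a necessary and sufficient condition for the Gevrey solutions along a coordinate subspace to be Nilsson series. Their exact orders are then given by slopes, in any codimension, see Corollary \ref{cor:index}.

The proofs replace $M$ by a single ordinary differential equation along a vector field whose orbits in the torus are Zariski dense. Such an equation has apparent singularities. The essential point, Proposition \ref{prop:divides}, is that they split off from all its symbols. This yields the convexity of $\Sigma(M)$, and it also lets us carry coefficient estimates across the walls created by the apparent singularities. The idea is akin to the polynomiality of the Sato--Kashiwara determinant \cite{SK} and to Kielak's theorem that Dieudonn\'e determinants over twisted Laurent rings have true Newton polytopes \cite{Kie}, although neither result is used.

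\section{Preliminaries.}

\subsection{Notations.}
Throughout, $M=D/I$ is holonomic. Put $S=\CC[x_1^{\pm1},\ldots,x_n^{\pm1}]$, $K=\CC(x)$ and $\theta_i=x_i\partial_i$. The dimension of $V=K\otimes_{\CC[x]}M$ is the holonomic rank $r$ of $M$. The \emph{singular divisor} of $M$ is
$$\Delta=\prod_f f^{m_f}\in S,$$
where $f$ runs over the irreducible elements of $S$ up to units, and $m_f$ is the multiplicity of the conormal variety of $\{f=0\}$ in the characteristic cycle of $M$. It is defined up to a unit, which we fix. We write $\New(f)\subseteq\RR^n$ for the Newton polytope of $f\in S$, and $|u|=\sum_i|u_i|$. A real vector is \emph{irrational} if its coordinates are linearly independent over $\QQ$.

A \emph{weight} is a pair $L=(w,s)\in\RR^n\times\RR_{\geq0}$. It gives degree $-w_i$ to $x_i$ and degree $w_i+s$ to $\partial_i$, hence degree $s$ to $\theta_i$. We denote by $\deg_L$ and $\ini_L$ the degree and the initial form of an operator. On $K$ they depend only on $w$ and are written $\deg_w$ and $\ini_w$. Set
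$$\rk_L(M)=\dim_K K\otimes_{\CC[x]}\bigl(\gr^L D/\ini_L(I)\bigr).$$
For $s=0$ this is $\rank(\ini_{(-w,w)}(I))$. By \cite{ACG}, the weights are partitioned into finitely many rational polyhedral cones on each of which $\ini_L(I)$ is constant.

\subsection{Newton polyhedra.}
A \emph{Newton polyhedron} is a set $\Sigma=\conv(E)+\RR_{\geq0}\cdot(0,-1)$ with $E\subseteq\ZZ^n\times\NN$ finite and nonempty. We regard a weight as the linear form $L(u,k)=sk-\<w,u\>$. Its maximum on $\Sigma$ is denoted by $h_\Sigma(L)$, and the face where it is attained by $\Sigma^L$. The \emph{height} of a face is the maximum of $k$ on it. Thus $\hgt\Sigma^{(w,s)}$ is the right derivative of $h_\Sigma(w,s)$ with respect to $s$. The \emph{top face} is $\Sigma^{(0,1)}$.

The \emph{chamber} of a vertex $\nu$ is
$$C_\nu=\{\gamma\in\RR^n\mid \nu\in\Sigma^{(\gamma,1)}\}.$$
The chambers are the maximal cells of a finite rational polyhedral subdivision of $\RR^n$.

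We call $w$ \emph{generic} for $\Sigma$ if $\Sigma^{(w,0)}$ is a vertical half-line, and we then denote its endpoint by $\nu(w)$. This holds outside finitely many rational hyperplanes, in particular for irrational $w$. The generic vectors with a given $\nu(w)$ form an open convex cone.

\subsection{Slopes.}\label{sub:slopes}
Let $w\in\ZZ^n\setminus\{0\}$. The completion of $K$ for $\deg_w$ is $\widehat K=\CC(y)((t))$, where $t,y_1,\ldots,y_{n-1}$ are monomial coordinates with $\deg_w t<0$ and $\deg_wy_i=0$. We recall the Levelt--Turrittin theorem at the generic point of a divisor.

\begin{theorem}[see {\cite[Section 2.3]{Ked}}]\label{thm:LT}
Over a finite Galois extension $k'((t^{1/e}))$ of $\widehat K$, the connection $V$ is a direct sum of connections $V_j$ with the following property. There are an element $q_j$ of this field and a basis of $V_j$ in which each $\theta_i$ has matrix $\theta_i(q_j)\mathrm{Id}+B_{ij}$, where the entries of $B_{ij}$ have degree $\leq0$. The $q_j$ may be taken distinct modulo elements of degree $\leq 0$, and then their classes and the $V_j$ are unique.
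\end{theorem}

The numbers $\max(0,\deg_wq_j)$, each repeated $\dim V_j$ times, are the \emph{slopes} $\mu_1(w),\ldots,\mu_r(w)$. They are homogeneous of degree one in $w$, and we put $\mu_i(0)=0$.

\subsection{Formal Nilsson solutions.}
A subset of $\ZZ^n$ is \emph{$w$--directed} if $\<w,u\>\geq\delta|u|-C$ on it, for some $\delta,C>0$. The vectors $w$ for which a given set is directed form an open convex cone. Let $\cF_w$ be the ring of series $\sum_{u\in\ZZ^n}c_ux^u$ with $w$--directed support. If $w$ is irrational, the geometric series shows that $\cF_w$ is a field, so it contains $K$. Put
$$\cN_w=\bigoplus_{v\in\CC^n/\ZZ^n}x^v\cF_w[\log x_1,\ldots,\log x_n],\qquad \cN_w(M)=\Hom_D(M,\cN_w).$$
We identify $\cN_w(M)$ with the space of series in $\cN_w$ annihilated by $I$, the \emph{formal Nilsson solutions in the direction $w$}. It is spanned by \emph{basic} solutions, that is, by those of the form
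\begin{equation}\label{eq:basic}
\phi=x^v\sum_{u\in\ZZ^n}x^up_u(\log x),
\end{equation}
where the polynomials $p_u$ have bounded degree. The support of $\phi$ is $\{u\mid p_u\neq0\}$. For irrational $w$ this is the notion used in \cite[Definition 2.6]{DMM} and \cite{Fer20}.

\begin{definition}
The set of \emph{Gevrey multi-orders} of a series \eqref{eq:basic} is
$$\cG(\phi)=\bigl\{\gamma\in\RR^n\bigm| \|p_u\|\leq C^{1+|u|}(1+|u|)^{\<\gamma,u\>}\text{ for some $C$ and all $u$}\bigr\},$$
where $\|\cdot\|$ is any norm on polynomials.
\end{definition}

This set is convex, and $\cG(Q\phi)\supseteq\cG(\phi)$ for $Q\in D$. If $\phi\in\cN_w$ and $0\in\cG(\phi)$, then $\phi$ converges near the compact torus $\{-\log|x_i|=Nw_i\}$ for all large $N$. When $u_i\geq0$ we have
\begin{equation}\label{eq:factorial}
u_i!\leq(1+|u|)^{u_i}\leq \exp(1+|u|)\,u_i!.
\end{equation}
So for a power series one may replace $(1+|u|)^{\<\gamma,u\>}$ by $\prod_iu_i!^{\gamma_i}$ in the definition.

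\subsection{Gevrey series solutions.}
Let $\tau$ be a nonempty proper subset of $\{1,\ldots,n\}$ with complement $\bt$, and let $Y_\tau=\{x_\bt=0\}$. Consider formal series $f=\sum_{\alpha\in\NN^\bt}f_\alpha(x_\tau)x_\bt^\alpha$ whose coefficients are holomorphic on a common neighborhood of $p\in Y_\tau$. Such a series is \emph{Gevrey of order $\sigma$} at $p$ if $\sum f_\alpha x_\bt^\alpha/\alpha!^{\sigma-1}$ converges near $p$. Every series of this kind annihilated by $I$ is Gevrey of some order (see \cite{Lau}, \cite{LM} and \cite[Section 1.5]{Fer20}), and we call it a \emph{Gevrey solution along $Y_\tau$}.

Let $D_\tau$ be the Weyl algebra in the variables $x_\tau$. The restriction $M_\tau=M/\sum_{j\in\bt}x_jM$ is a holonomic $D_\tau$--module \cite[Section 5.2]{SST}, whose rank we denote by $r_\tau$. For every $D_\tau$--module $\cS$, Taylor's formula gives a bijection
\begin{equation}\label{eq:Taylor}
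\Hom_{D_\tau}(M_\tau,\cS)\simeq\Hom_D(M,\cS[[x_\bt]]),\qquad
\psi\longmapsto\Bigl(m\mapsto\sum_\alpha\psi(\partial_\bt^\alpha m)\frac{x_\bt^\alpha}{\alpha!}\Bigr).
\end{equation}
In particular, the Gevrey solutions at a general point of $Y_\tau$ form a space of dimension $r_\tau$.

\section{The secondary polyhedron of a holonomic module.}

Fix an irrational vector $\lambda\in\RR^n$, and put $\theta=\sum_i\lambda_i\theta_i$ and $R=S\<\theta\>$. For nonzero $Q\in R$, let $\Sigma(Q)$ be the Newton polyhedron generated by the $(u,k)$ such that $x^u\theta^k$ occurs in $Q$. Our statements about a module of rank zero are immediate, so we assume $r>0$ in the proofs.

\begin{lemma}\label{lemma:theta}
If a nonzero $f\in S$ divides $\theta(f)$, then $f$ is a unit. Every algebraic function annihilated by $\theta$ is constant.
\end{lemma}

\begin{proof}
If $\theta(f)=gf$ with $g\neq0$, then $\New(g)+\New(f)\subseteq\New(f)$, so $g$ is constant. Thus $f$ is always an eigenvector of $\theta$. Distinct monomials have distinct eigenvalues, which gives the first claim. Applied to a numerator and a denominator, it gives the second claim for rational functions. The general case follows by considering the coefficients of the minimal polynomial.
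\end{proof}

We call $\ee\in M$ \emph{cyclic} if $\ee,\theta\ee,\ldots,\theta^{r-1}\ee$ is a basis of $V$. Cyclic elements exist by the cyclic vector theorem. If $\ee$ is cyclic and $m\in M$, then $m+a\ee$ is cyclic for all but finitely many $a\in\CC$. Hence every element of $M$ is a difference of two cyclic elements.

\begin{definition}
An \emph{equation} of a cyclic element $\ee$ is an operator $P\in R$ of order $r$ that annihilates $\ee$ in $S\otimes_{\CC[x]}M$ and has leading coefficient $c\Delta$ with $c\in S$. We call $c$ the \emph{apparent factor} of $P$.
\end{definition}

Equations exist, by clearing denominators. The next lemma is a form of the classical computation of slopes by Newton polygons.

\begin{lemma}\label{lemma:rank}
Let $P$ be an equation and let $L=(w,s)$ be an integral weight. Then
$$\rk_L(M)=\#\{i\mid\mu_i(w)\leq s\}=\hgt\Sigma(P)^L.$$
\end{lemma}

\begin{proof}
All three numbers equal $r$ if $w=0$, so let $w\neq0$. Let $\Theta$ be either $\{\theta_1,\ldots,\theta_n\}$ or $\{\theta\}$. Let $\ee$ generate $V$ over $K\<\Theta\>$, with annihilator $J$. We claim that
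\begin{equation}\label{eq:graded}
\gr^LK\<\Theta\>/\ini_L(J)\ \text{ is free of rank }\#\{i\mid\mu_i(w)\leq s\}\text{ over }\gr^LK.
\end{equation}
The ring $\gr^LK$ is the localization of $\CC[x]$ at the nonzero $w$--homogeneous polynomials. So for the first choice of $\Theta$ and $J=KI$, the rank in \eqref{eq:graded} is $\rk_L(M)$. For the second choice and $J=K\<\theta\>P$, it is the order of $\ini_L(P)$, which is $\hgt\Sigma(P)^L$. It therefore suffices to prove the claim. We may replace $K$ by $\widehat K$, since by density this does not change $\ini_L(J)$.

By Theorem \ref{thm:LT} and Galois descent, $\widehat K\otimes V=V^-\oplus V^+$, where $V^-$ has slopes $\leq s$ and $V^+$ has slopes $>s$. Let $\deg y$ be the largest degree of a coordinate of $y$ in the bases given by that theorem. On $V^-$, each $\theta_i$ raises degrees by at most $s$.

Consider a summand $V_j$ of slope $>s$. The leading term of $q_j$ is a nonconstant algebraic function, so $\deg_w\theta(q_j)=\deg_wq_j>0$ by Lemma \ref{lemma:theta}. The operator $\theta-\theta(q_j)$ does not raise degrees on $V_j$. By completeness, $\theta$ is bijective on $V_j$ and raises degrees by exactly $\deg_wq_j$. Hence $\theta$ is bijective on $V^+$, and there is $s'>s$ with $\deg\theta^{-1}y\leq\deg y-s'$ for $y\in V^+$.

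Now put $\delta(y)=\inf\{\deg_LQ\mid Q\in\widehat K\<\Theta\>,\ Q\ee=y\}$. This is an ultrametric seminorm, written additively, whose graded module is the one in \eqref{eq:graded}. We have $\delta(\theta y)\leq s+\delta(y)$. Since the dimension is finite, $\delta\leq\deg+C$ for some $C$. For $y\in V^+$ and all $j\in\NN$ it follows that
$$\delta(y)\leq js+\delta(\theta^{-j}y)\leq\deg y+C-j(s'-s),$$
so $\delta(y)=-\infty$. On the other hand, if $Q\ee=y$, the components in $V^-$ satisfy $\deg y^-\leq\deg_LQ+\deg\ee^-$. Thus $\delta$ is finite outside $V^+$ and induces a norm on $V^-$. A finite dimensional normed space over a complete discretely valued field has an orthogonal basis. This proves \eqref{eq:graded}.
\end{proof}

Let $L=(w,s)$ be integral with $s>0$. Then $\gr^LR=S[\xi]$, where $\xi$ is the symbol of $\theta$. Let $N$ be a finitely generated torsion $R$--module, endowed with a good $L$--filtration. Define, up to a unit,
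$$\dv_L(N)=\prod_g g^{\,\operatorname{length}(\gr N)_{(g)}}\in S[\xi],$$
where $g$ runs over the irreducible elements of $S[\xi]$. The Rees ring of $R$ is an Ore extension of a commutative Noetherian ring, hence Noetherian. So the usual argument for characteristic cycles (see \cite[Section 4.1]{SW}) shows that $\dv_L(N)$ is independent of the filtration and multiplicative in exact sequences. Clearly $\dv_L(R/RQ)=\ini_L(Q)$. We write $F=(0,1)$ for the weight of the order filtration.

\begin{prop}\label{prop:divides}
Let $P$ be an equation of $\ee$ with apparent factor $c$, and consider the submodule $R\ee$ of $S\otimes M$. For every integral weight $L=(w,s)$ with $s>0$,
$$\ini_w(c)\cdot\dv_L(R\ee)\quad\text{divides}\quad\ini_L(P)\quad\text{in }S[\xi].$$
\end{prop}

\begin{proof}
We first show that $\dv_F(R\ee)$ divides $\Delta\xi^r$. It divides $\ini_F(P)=c\Delta\xi^r$, so we must check that an irreducible $f\in S$ occurs in it with exponent at most $m_f$.

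Let $O=S_{(f)}$, and take a good filtration of the $D$--module $M$ for the order. The support of $O\otimes\gr M$ lies in the union of the zero section and the conormal variety of $\{f=0\}$. At a conormal vector $\eta\,df$ we have $\xi=\eta\,\theta(f)$, and $\theta(f)$ is a unit of $O$ by Lemma \ref{lemma:theta}. Hence these two components map isomorphically onto the divisors $\xi=0$ and $f=0$ of $\operatorname{Spec}O[\xi]$. It follows that $O\otimes\gr M$ is finitely generated over $O[\xi]$ and has length $m_f$ at $(f)$. So the filtration of $O\otimes M$ is also good over $O\<\theta\>$. By additivity, the submodule $O\otimes R\ee$ has multiplicity at most $m_f$ at $(f)$, as required.

Next, consider the exact sequence
$$0\longrightarrow N\longrightarrow R/RP\longrightarrow R\ee\longrightarrow0.$$
Since $\ee$ is cyclic and $P$ has order $r$, we have $K\otimes_SN=0$. A nonzero $S$--torsion module contains a nonzero element annihilated by an irreducible element of $S$. As $N$ is Noetherian, it therefore has a finite filtration with quotients $R/J_i$, where the left ideal $J_i$ contains an irreducible $f_i\in S$.

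If $J_i\neq Rf_i$, then $\ini_F(J_i)$ strictly contains the prime ideal $(f_i)$, and so $\dv_F(R/J_i)=1$. Thus $\dv_F(N)$ is the product $c'$ of those $f_i$ for which $J_i=Rf_i$. From $c\Delta\xi^r=c'\dv_F(R\ee)$ and the first part of the proof we deduce that $c$ divides $c'$.

The same filtration of $N$ shows that $\ini_w(c')$ divides $\dv_L(N)$. We conclude because $\ini_L(P)=\dv_L(N)\dv_L(R\ee)$.
\end{proof}

\begin{theorem}\label{thm:polyhedron}
There is a unique Newton polyhedron $\Sigma(M)$ such that
\begin{equation}\label{eq:support}
h_{\Sigma(M)}(w,s)=\deg_w\Delta+\sum_{i=1}^r\max(s,\mu_i(w))\qquad\text{for all }w\in\ZZ^n,\ s\geq0.
\end{equation}
It has the following properties.
\begin{enumerate}
\item[i)] Its top face is $\New(\Delta)\times\{r\}$.
\item[ii)] For every weight $L$ we have $\hgt\Sigma(M)^L=\rk_L(M)$. In particular, $\hgt\Sigma(M)^{(w,0)}=\rank(\ini_{(-w,w)}(I))$ for all $w\in\RR^n$.
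\item[iii)] If $M'$ is a submodule of $M$, then $\Sigma(M)=\Sigma(M')+\Sigma(M/M')$ up to a horizontal translation.
\item[iv)] For every irrational $\lambda$ and every equation $P$ with apparent factor $c$,
\begin{equation}\label{eq:Minkowski}
\Sigma(P)=\Sigma(M)+\bigl(\New(c)\times\{0\}\bigr).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $P$ be an equation and put $h(w,s)=h_{\Sigma(P)}(w,s)-\deg_wc$. For fixed $w\in\ZZ^n$ and large $s$ we have $h(w,s)=\deg_w\Delta+rs$. By Lemma \ref{lemma:rank} and homogeneity, the right derivative of $h(w,s)$ at a rational $s$ is $\#\{i\mid\mu_i(w)\leq s\}$. So $h$ agrees with the right-hand side of \eqref{eq:support}. In particular, it depends on neither $\lambda$ nor $P$.

The function $h$ is continuous, and it is linear on the cones of a finite rational fan. Let $L=(w,s)$ be integral with $s>0$. By Proposition \ref{prop:divides}, the quotient $E=\ini_L(P)/\ini_w(c)$ belongs to $S[\xi]$. For small $L'\in\RR^{n+1}$ we have
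$$h(L+L')-h(L)=\deg_{L'}\ini_L(P)-\deg_{L'}\ini_w(c)=\deg_{L'}E,$$
which is a maximum of linear functions of $L'$. Thus $h$ is convex near $L$. Each cone of the fan has an integral point in its relative interior. Hence $h$ is locally convex on $\{s>0\}$, and therefore convex.

So $h$ is the maximum of its linear pieces. Each piece is evaluation at a point of $\ZZ^n\times\NN$, namely the difference between a vertex of $\Sigma(P)$ and a vertex of $\New(c)\times\{0\}$. These points generate a Newton polyhedron with support function $h$. This proves existence and iv), and uniqueness is clear.

Property i) follows from \eqref{eq:support} for large $s$. Property iii) holds because characteristic cycles and multisets of slopes are additive. For integral $L$, property ii) is Lemma \ref{lemma:rank}. An arbitrary $L$ can be replaced by an integral weight with the same initial ideal and the same face, since the two partitions into cones are rational.
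\end{proof}

\begin{remark}
If $n=1$ and $M=D/DP$, then $\Sigma(M)$ is the polygon of the introduction. In general, for primitive $w$, the $\mu_i(w)$ are the slopes at $t=0$ of the restriction of $M$ to a general curve $x_i=c_it^{w_i}$. So \eqref{eq:support} says that the polygons of all these ordinary differential equations are the images of one polyhedron under the projections $(u,k)\mapsto(\<w,u\>,k)$. By \eqref{eq:Minkowski}, this polyhedron is determined by $\Delta$ and a single equation.
\end{remark}

\begin{example}\label{ex:exp}
Let $f,g\in S$ be nonzero and coprime, with $g$ squarefree, and let $M=S[1/g]\exp(f/g)$. Then $\Delta=g^2$ and $\mu_1(w)=\max(0,\deg_wf-\deg_wg)$. Hence $\Sigma(M)=\Sigma(g^2\theta+fg)$. The function $\mu_1$ alone is usually not convex, so the term $\deg_w\Delta$ in \eqref{eq:support} cannot be omitted.
\end{example}

The next result explains our terminology and is not needed later. Let $A$ be a pointed integer $d\times n$ matrix whose columns $a_1,\ldots,a_n$ are distinct and generate $\ZZ^d$, and put $a_0=0$. Given a triangulation of $\{a_0,\ldots,a_n\}$, let $\varphi_j$ be the total normalized volume of the simplices having $a_j$ as a vertex. The \emph{secondary polytope} $\mathrm{Sec}$ is the convex hull of the vectors $(\varphi_1,\ldots,\varphi_n,\varphi_0)$, see \cite[Chapter 7]{GKZbook}.

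\begin{prop}\label{prop:GKZ}
For generic $\beta$, the secondary polyhedron of the $A$--hypergeometric module $M_A(\beta)$ is a horizontal translate of $\mathrm{Sec}+\RR_{\geq0}\cdot(0,-1)$.
\end{prop}

\begin{proof}
A rational weight $L=(w,s)$ with $s>0$ is maximal on the face of $\mathrm{Sec}$ that corresponds to the regular subdivision with heights $0$ at $a_0$ and $w_j+s$ at $a_j$. Let $\{a_0\}\cup\eta$ run over the maximal cells containing $a_0$. Let $X_\eta$ be the affine toric variety of $\eta$, in the space of the symbols $\xi_j$ of the $\partial_j$. By \cite[Sections 2 and 4]{SW}, for generic $\beta$ the $L$--characteristic cycle of $M_A(\beta)$ is the intersection product of $\sum_\eta[\ZZ^d:\ZZ\eta]\,[\CC^n\times X_\eta]$ with the $d$ hypersurfaces $\sum_ja_{ij}x_j\xi_j=0$.

For general $L$ the cells are simplices and the $X_\eta$ are coordinate subspaces. So $\rk_L(M_A(\beta))=\sum_\eta[\ZZ^d:\ZZ\eta]=\varphi_0$. Thus the two support functions have the same derivative in $s$, and it remains to compare the top faces.

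For $L=F$, the sets $\eta$ are the facets of $\conv(a_0,\ldots,a_n)$ that avoid $a_0$, and the $X_\eta$ are cones. The principal determinant $E_\eta$ is the Chow form of the projectivization of $X_\eta$, evaluated at the $d$ linear forms above \cite[Section 10.1]{GKZbook}. Projectivizing the intersection product and pushing it forward to $(\CC^*)^n$ therefore gives $\Delta=\prod_\eta E_\eta^{[\ZZ^d:\ZZ\eta]}$. By \cite[Chapter 10, Theorem 1.4]{GKZbook}, $\New(E_\eta)$ is the secondary polytope of $\eta$ for the lattice $\ZZ\eta$. For generic $w$ and large $s$, the triangulation induced by $(w,s)$ is the cone with apex $a_0$ over the triangulations of the facets $\eta$ induced by $w$. Hence the top face of $\mathrm{Sec}$ is also $\sum_\eta[\ZZ^d:\ZZ\eta]\New(E_\eta)$.
\end{proof}

\section{Dimension and growth of formal Nilsson solutions.}

Unless otherwise stated, generic vectors, vertices and chambers refer to $\Sigma(M)$.

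\begin{lemma}\label{lemma:count}
Let $w$ be irrational and let $k=\hgt\nu(w)$. Then $\dim\cN_w(M)=k$, and all elements of $\cN_w(M)$ have degree less than $k$ in $\log x$.
\end{lemma}

\begin{proof}
Take $\lambda=w$. After multiplication by a monomial, an equation has the form
$$P=b(\theta)+\sum_{g\in G}x^gq_g(\theta),$$
where $G$ is finite and $\<w,g\>>0$ for all $g\in G$. By \eqref{eq:Minkowski}, $\deg b=k$.

Adjoin a variable $\ell$ with $\theta(\ell)=1$, and let $\kappa\in\CC$. A series $\exp(\kappa\ell)\sum_ux^up_u(\ell)$ in $\exp(\kappa\ell)\cF_w[\ell]$ is annihilated by $P$ if and only if
$$b\bigl(\kappa+\<w,u\>+\partial_\ell\bigr)p_u=-\sum_{g\in G}q_g\bigl(\kappa+\<w,u-g\>+\partial_\ell\bigr)p_{u-g}\qquad\text{for all }u.$$
The operator on the left is surjective on $\CC[\ell]$. Its kernel has dimension $k_u$, the multiplicity of $\kappa+\<w,u\>$ as a root of $b$. Only finitely many $k_u$ are nonzero. By induction on $\<w,u\>$, every solution is supported in the $w$--directed set $\{u\mid k_u>0\}+\NN G$. On this set the recurrence can be solved step by step, with $k_u$ free constants at the step $u$ and with degrees bounded by $\sum k_u$. So the solutions form a space of dimension $\sum_uk_u$.

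The operators $\theta_i$ act on $U=\Hom_K(V,\cF_w)$ and commute. Let $U_\kappa$ be the generalized eigenspace of $\theta$ for the eigenvalue $-\kappa$. The map
$$y\longmapsto\exp(\kappa\ell)\sum_j\frac{(-\ell)^j}{j!}(\theta+\kappa)^jy$$
identifies $U_\kappa$ with the kernel of $\theta$ on $\exp(\kappa\ell)U[\ell]$. Evaluation at the cyclic element identifies this kernel with the space just computed. Therefore, if $\mathcal K$ is a set of representatives of $\CC/\<w,\ZZ^n\>$, then $\sum_{\kappa\in\mathcal K}\dim U_\kappa=\deg b=k$.

Each $U_\kappa$ is finite dimensional and stable under all the $\theta_i$. So it is the direct sum of the joint generalized eigenspaces $U_{(v)}$ for the eigenvalues $-v$ with $\<w,v\>=\kappa$. In the same way as above,
$$y\longmapsto x^v\sum_{j\in\NN^n}\prod_i\frac{(-\log x_i)^{j_i}}{j_i!}(\theta_i+v_i)^{j_i}y$$
identifies $U_{(v)}$ with $\Hom_D(M,x^v\cF_w[\log x])$. Since $w$ is irrational, the vectors $v$ with $\<w,v\>\in\mathcal K$ form a set of representatives of $\CC^n/\ZZ^n$. Hence $\dim\cN_w(M)=k$. The bound on logarithms holds because a product of $k$ commuting nilpotent operators on a space of dimension at most $k$ is zero.
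\end{proof}

\begin{lemma}\label{lemma:barrier}
Let $\lambda$ be irrational and let $\psi\in\cN_\lambda$ be a series of the form \eqref{eq:basic}. Suppose that $\psi$ is annihilated by a nonzero $Q\in R$, and let $C$ be the chamber of a vertex of $\Sigma(Q)$.
\begin{enumerate}
\item[i)] If $\cG(\psi)$ meets the interior of $C$, then $C\subseteq\cG(\psi)$.
\item[ii)] Suppose that this is the vertex of $\Sigma(Q)$ selected by an irrational vector $w$. Then $\psi\in\cN_w$ if and only if $C\subseteq\cG(\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying $Q$ by a monomial, we may assume that the vertex is $(0,m)$. Write $Q=q_0(\theta)+\sum_{g\in G}x^gq_g(\theta)$, where $0\notin G$, $\deg q_0=m$ and $\deg q_g=d_g\geq0$. Then $C$ is defined by the inequalities $d_g-m\leq\<\gamma,g\>$ for $g\in G$, and its interior by the strict inequalities.

On the coefficient $p_u$, the operator $\theta$ acts as $\<\lambda,v+u\>$ plus a fixed nilpotent operator. On the support of $\psi$, the number $\<\lambda,u\>$ grows linearly with $|u|$. So $Q\psi=0$ gives a constant $C_0$ such that
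\begin{equation}\label{eq:recurrence}
\|p_u\|\leq C_0\sum_{g\in G}(1+|u|)^{d_g-m}\|p_{u-g}\|\qquad\text{for all large }|u|.
\end{equation}
Outside the support this inequality is trivial. Call $\rho:\ZZ^n\to\RR_{>0}$ a \emph{barrier} if
\begin{equation}\label{eq:barrier}
C_0\sum_{g\in G}(1+|u|)^{d_g-m}\rho(u-g)\leq\tfrac12\rho(u)\qquad\text{for all large }|u|.
\end{equation}

For $A\geq1$ and $\eta,\gamma\in\RR^n$, let $\rho(u)=A^{|u|}\exp\<\eta,u\>\,(1+|u|)^{\<\gamma,u\>}$. Then
$$\rho(u-g)/\rho(u)\leq C_1A^{|g|}\exp(-\<\eta,g\>)\,(1+|u|)^{-\<\gamma,g\>},$$
where $C_1$ depends only on $\gamma$ and $G$. This provides two kinds of barriers.

(a) If $\gamma$ is interior to $C$, then $\rho$ is a barrier for $\eta=0$ and any $A$.

(b) If $\gamma$ is any point of $C$, choose an interior point $\gamma'$ and take $A=1$ and $\eta=N(\gamma'-\gamma)$. Whenever $d_g-m=\<\gamma,g\>$ we have $\<\gamma'-\gamma,g\>>0$. So $\rho$ is a barrier when $N$ is large.

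Below, $B$ denotes a finite set outside which \eqref{eq:recurrence} holds, as well as \eqref{eq:barrier} for the barriers in use.

We prove i). By hypothesis and (a), there is a barrier $\rho_1$ such that $\|p_u\|/\rho_1(u)$ is bounded. Let $\gamma\in C$, and let $\rho_2$ be the barrier given by (b), multiplied by a constant so that $\|p_u\|\leq\rho_2(u)$ on $B$. Let $t\geq0$ be the least number such that $\|p_u\|\leq\rho_2(u)+t\rho_1(u)$ for all $u$. By \eqref{eq:recurrence} and \eqref{eq:barrier}, the same bound holds with $t/2$ in place of $t$. Hence $t=0$ and $\gamma\in\cG(\psi)$.

In ii) we have $\<w,g\>>0$ for all $g\in G$. If $\psi\in\cN_w$, induction on $\<w,u\>$ over the support gives $\|p_u\|\leq\rho_2(u)$ for each $\rho_2$ as above. So $C\subseteq\cG(\psi)$.

Conversely, suppose that $C\subseteq\cG(\psi)$ and take $\rho_1$ as above. The complement of $B+\NN G$ is stable under $u\mapsto u-g$ for $g\in G$. So the supremum $t<\infty$ of $\|p_u\|/\rho_1(u)$ on this complement satisfies $t\leq t/2$. Thus $\psi$ is supported in $B+\NN G$, which is $w$--directed.
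\end{proof}

By \eqref{eq:Minkowski}, the chambers of an equation subdivide those of $\Sigma(M)$. The next lemma will let us cross the additional walls.

\begin{lemma}\label{lemma:wall}
Let $P$ be an equation of $\ee$. Let $W$ be a common facet of two chambers of $\Sigma(P)$ that lie in the same chamber of $\Sigma(M)$. Then there is a nonzero $Q\in R$ with $Q\ee=0$ such that $W$ meets the interior of a chamber of $\Sigma(Q)$.
\end{lemma}

\begin{proof}
Choose a rational point $\gamma$ in the relative interior of $W$, and let $L=(w,s)$ be a positive integral multiple of $(\gamma,1)$ with integer entries. Then $\Sigma(M)^L$ is a vertex and $\Sigma(P)^L$ is an edge. By \eqref{eq:Minkowski}, this edge is parallel to $(g,0)$ for a primitive $g\in\ZZ^n$. So $W$ has nonempty interior in the hyperplane $g^\perp$. Complete $x^g$ to a system of monomial coordinates $x^g,z_1,\ldots,z_{n-1}$.

The Newton polytope of the polynomial $\ini_L(P)/\ini_w(c)$ is the point $\Sigma(M)^L$, so this polynomial has a single term. By Proposition \ref{prop:divides}, $\dv_L(R\ee)$ is a power of $\xi$. Let $J\subseteq R$ be the annihilator of $\ee$. It follows that the ring $S[\xi^{\pm1}]/(\ini_L(J))$ is zero or has dimension at most $n-1$. Hence the $n$ elements $z_1,\ldots,z_{n-1},\xi$ satisfy a nonzero polynomial relation in this ring. Multiplying the relation by a power of $\xi$ and taking a homogeneous component, we find $Q\in J$ with
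$$0\neq\ini_L(Q)\in\CC[z_1,\ldots,z_{n-1},\xi].$$
The degrees of the $z_i$ are coordinates on $g^\perp$. So for a general $\gamma'\in W$ close to $\gamma$, the monomials of $\ini_L(Q)$ have distinct $(\gamma',1)$--degrees. Then $\ini_{(\gamma',1)}(Q)$ has a single term, which means that $\gamma'$ is interior to a chamber of $\Sigma(Q)$.
\end{proof}

\begin{theorem}\label{thm:growth}
Let $\phi$ be a basic Nilsson solution of $M$ in some direction.
\begin{enumerate}
\item[i)] The set $\cG(\phi)$ is a nonempty convex union of chambers of $\Sigma(M)$. In particular, it is a closed rational polyhedron.
\item[ii)] For every generic $w$, we have $\phi\in\cN_w(M)$ if and only if $C_{\nu(w)}\subseteq\cG(\phi)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The directions of $\phi$ form an open set, so $\phi\in\cN_\lambda$ for some irrational $\lambda$. We use this $\lambda$ to define $\theta$. Let $\ee$ be a cyclic element with equation $P$, and let $\psi$ be the image of $\ee$ under the homomorphism $M\to\cN_\lambda$ given by $\phi$. We first prove two statements about $\psi$.

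(A) \emph{If $\cG(\psi)$ meets the interior of a chamber $C$ of $\Sigma(M)$, then it contains $C$.}

By Lemma \ref{lemma:barrier} ii) for $Q=P$ and $w=\lambda$, the convex set $\cG(\psi)$ has nonempty interior. So it meets the interior of a chamber $C'\subseteq C$ of $\Sigma(P)$, and it contains $C'$ by Lemma \ref{lemma:barrier} i). Let $C''\subseteq C$ be a chamber of $\Sigma(P)$ sharing a facet $W$ with $C'$. Take $Q$ as in Lemma \ref{lemma:wall}. Then $Q\psi=0$, and Lemma \ref{lemma:barrier} i) shows that $\cG(\psi)$ contains a neighborhood of a point of $W$. Hence it meets the interior of $C''$, and so it contains $C''$. Any two chambers of $\Sigma(P)$ inside $C$ are joined by a chain of such steps. This proves (A).

(B) \emph{For irrational $w$, we have $\psi\in\cN_w$ if and only if $C_{\nu(w)}\subseteq\cG(\psi)$.}

The chamber of the vertex of $\Sigma(P)$ selected by $w$ lies in $C_{\nu(w)}$. So (B) follows from Lemma \ref{lemma:barrier} ii) and (A).

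Now write $1\in M$ as a difference of two cyclic elements. Then $\phi=\psi_1-\psi_2$, where $\psi_1,\psi_2\in D\phi$ satisfy (A) and (B). We have $\cG(\phi)=\cG(\psi_1)\cap\cG(\psi_2)$, and $\phi\in\cN_w$ if and only if both $\psi_i$ lie in $\cN_w$. So $\phi$ satisfies (A) and (B) as well.

By (B), the convex set $\cG(\phi)$ contains $C_{\nu(\lambda)}$, so it lies in the closure of its interior. It is therefore covered by the chambers whose interiors it meets. By (A) it equals their union, which proves i).

The generic vectors with a given vertex form an open convex cone, and this cone is the convex hull of its irrational points. The directions of $\phi$ also form an open convex set. So ii) follows from (B).
\end{proof}

\begin{theorem}\label{thm:dimension}
For every holonomic module $M=D/I$ and every generic $w$,
$$\dim_\CC\cN_w(M)=\hgt\nu(w)=\rank(\ini_{(-w,w)}(I)).$$
The space $\cN_w(M)$ depends only on the vertex $\nu(w)$, and its elements have degree less than $\hgt\nu(w)$ in $\log x$. If $\hgt\nu(w)=r$, they converge on a common open set and give all the holomorphic solutions of $M$ there.
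\end{theorem}

\begin{proof}
By Theorem \ref{thm:growth} ii), the space depends only on $\nu(w)$. So we may compute it at an irrational vector, using Lemma \ref{lemma:count}. The second equality is Theorem \ref{thm:polyhedron} ii).

If $\hgt\nu(w)=r$, then $\nu(w)$ lies on the top face, that is, $0\in C_{\nu(w)}$. Hence $0\in\cG(\phi)$ for every basic $\phi\in\cN_w(M)$. We obtain $r$ linearly independent convergent solutions, and they form a basis at the nonsingular points of their common domain.
\end{proof}

\begin{cor}
Let $\sum_{u\in\NN^n}c_ux^u$ be a $D$--finite formal power series. The vectors $\gamma\in\RR^n$ for which $\sum_uc_ux^u/(u_1!^{\gamma_1}\cdots u_n!^{\gamma_n})$ converges near the origin form a nonempty closed rational polyhedron.
\end{cor}

\begin{proof}
The annihilator of the series in $D$ has finite rank and is Weyl closed, so it is holonomic \cite[Theorem 1.4.15]{SST}. Apply Theorem \ref{thm:growth} i) and \eqref{eq:factorial}.
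\end{proof}

We can also say exactly for which systems the conclusions of \cite[Section 2.5]{SST} on ranks and Nilsson bases remain true.

\begin{cor}
Let $Z\subseteq\ZZ^n$ be a finite set containing generators of each maximal cone on which $w\mapsto\deg_w\Delta$ is linear. The following conditions are equivalent.
\begin{enumerate}
\item[i)] For every generic $w$, the module $M$ has a basis of convergent solutions in $\cN_w$.
\item[ii)] $\rank(\ini_{(-w,w)}(I))=r$ for all $w\in\RR^n$.
\item[iii)] $\rank(\ini_{(-w,w)}(I))=r$ for all $w\in Z$.
\item[iv)] $\Sigma(M)=\New(\Delta)\times(-\infty,r]$.
\end{enumerate}
\end{cor}

\begin{proof}
Every face $\Sigma(M)^{(w,0)}$ contains a vertex selected by a generic vector. So i) and ii) are equivalent, by Theorem \ref{thm:dimension} and Theorem \ref{thm:polyhedron} ii). The latter also shows that iv) implies ii), and ii) trivially implies iii).

The function $h_{\Sigma(M)}(w,0)-\deg_w\Delta$ extends $\sum_i\mu_i(w)$. It is nonnegative, homogeneous, and convex on each of the given cones. Under iii) it vanishes on $Z$ by Lemma \ref{lemma:rank}, hence everywhere. Then \eqref{eq:support} gives iv).
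\end{proof}

\begin{remark}
The polyhedron does not decide which chambers, beyond those given by Theorem \ref{thm:growth} ii), belong to $\cG(\phi)$. Already for $n=1$ this depends on the vanishing of Stokes multipliers and connection coefficients.
\end{remark}

\section{Gevrey versus formal Nilsson solutions of a holonomic module.}

Fix $\tau$ and vectors $w'\in\RR^\tau$ and $w''\in\RR_{>0}^\bt$. Put $w=(\epsilon w',w'')$, where $\epsilon>0$ is small. Let $\cN_w^\tau(M)\subseteq\cN_w(M)$ be the subspace of solutions in which the variables $x_\bt$ occur with exponents in $\NN$ and without logarithms.

\begin{lemma}\label{lemma:iterated}
For all sufficiently small $\epsilon>0$ we have $\cN_w^\tau(M)=\Hom_D(M,\cN_{w'}[[x_\bt]])$.
\end{lemma}

\begin{proof}
The inclusion $\subseteq$ is clear. By \eqref{eq:Taylor}, the right-hand side is $\cN_{w'}(M_\tau)$. This space is finite dimensional, because any finitely many of its elements are also solutions in a nearby irrational direction, where Lemma \ref{lemma:count} applies. As $M_\tau$ is finitely generated, the space is spanned by series $\phi$ of the form \eqref{eq:basic}, with $v_\bt=0$ and with bounded degree in $\log x_\tau$. It suffices to show that the support of such a $\phi$ satisfies
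\begin{equation}\label{eq:cone}
\<w',u_\tau\>\geq\delta|u_\tau|-C(1+|u_\bt|)
\end{equation}
for some $\delta,C>0$. Indeed, since $u_\bt\in\NN^\bt$, the support is then $w$--directed for small $\epsilon$.

The vectors $w'$ satisfying \eqref{eq:cone} form a convex set, and $\phi$ comes from $\cN_{\tilde w}(M_\tau)$ for all $\tilde w$ near $w'$. So we may assume that $w'$ is irrational. Choose an irrational $\omega\in\RR_{>0}^\bt$, and order $\ZZ^n$ first by $\<\omega,u_\bt\>$ and then by $\<w',u_\tau\>$. The support of $\phi$ is well ordered.

Since $V$ has finite dimension, a nonzero $Q\in R$ annihilates $\phi$. After multiplication by a monomial, $Q=b(\theta)+\sum_{g\in G}x^gq_g(\theta)$, where $b\neq0$ and all $g\in G$ are positive for our order. The set $B$ of those $u$ with $b(\<\lambda,v+u\>)=0$ is finite. If $u\notin B$ lies in the support, then so does $u-g$ for some $g\in G$. By well ordering, the support lies in $B+\NN G$. For small $\epsilon_0>0$ the vector $(\epsilon_0w',\omega)$ is positive on $G$. So the support is directed for this vector, which gives \eqref{eq:cone}.
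\end{proof}

\begin{theorem}\label{thm:Gevrey}
Assume that $w'$ is generic for $\Sigma(M_\tau)$ and selects the vertex $\nu'$. For sufficiently small $\epsilon>0$ the following statements hold.
\begin{enumerate}
\item[i)] $\dim_\CC\cN_w^\tau(M)=\hgt\nu'$.
\item[ii)] The space $\cN_w^\tau(M)$ is the space of all Gevrey solutions of $M$ along $Y_\tau$, at the points of some nonempty open subset of $Y_\tau$, if and only if $\nu'$ lies on the top face of $\Sigma(M_\tau)$.
\item[iii)] The condition in {\rm ii)} is satisfied if $w''$ is irrational and the faces of $\Sigma(M)$ defined by the weights $(w,0)$ and $((0,w''),0)$ have the same height.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lemma:iterated} and \eqref{eq:Taylor}, $\cN_w^\tau(M)\simeq\cN_{w'}(M_\tau)$. So i) is Theorem \ref{thm:dimension} for $M_\tau$.

If $\hgt\nu'=r_\tau$, the same theorem identifies $\cN_{w'}(M_\tau)$ with the holomorphic solutions of $M_\tau$ on an open set. By \eqref{eq:Taylor}, these correspond to the Gevrey solutions of $M$. If $\hgt\nu'<r_\tau$, then $\cN_w^\tau(M)$ has smaller dimension than the space of Gevrey solutions at a general point. This proves ii).

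For iii) we may assume that $r_\tau>0$. Put $\theta'=\sum_{i\in\tau}\lambda_i\theta_i$ and $V_\tau=\CC(x_\tau)\otimes M_\tau$. Take a general linear combination $\ee$ of a cyclic element of $M$ and a lift of a $\theta'$--cyclic element of $M_\tau$. Then both $\ee$ and its class $\overline\ee\in M_\tau$ are cyclic. Let $P$ and $P'$ be their equations.

Since $w''$ is irrational, we may assume after multiplication by a monomial that
$$P=P_0(x_\tau,\theta)+\sum_{\<w'',\alpha\>>0}x_\bt^\alpha P_\alpha(x_\tau,\theta),\qquad P_0\neq0.$$
By \eqref{eq:Minkowski}, the two heights in iii) are the orders of $\ini_{(w',0)}(P_0)$ and of $P_0$. So these orders are equal.

Apply \eqref{eq:Taylor} to the natural map $M_\tau\to V_\tau$. It sends $\ee$ to a series in $V_\tau[[x_\bt]]$ that has constant term $\overline\ee$ and is annihilated by $P$. The term of lowest $w''$--weight gives $P_0(x_\tau,\theta')\overline\ee=0$ in $V_\tau$. Therefore $aP_0(x_\tau,\theta')=QP'$ for a nonzero Laurent polynomial $a$ and an operator $Q$. Initial forms are multiplicative, and taking them cannot increase the order. So $\ini_{(w',0)}(P')$ has the same order as $P'$. By \eqref{eq:Minkowski} for $M_\tau$, this means that $\hgt\nu'=r_\tau$.
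\end{proof}

In these terms, \cite[Theorem 3.3]{Fer20} says that the condition in ii) holds for $M_A(\beta)$ when $A_\tau$ is pointed of full rank and $w'$ is a generic perturbation of $(1,\ldots,1)$.

Assume now that the condition in ii) holds, and let $\phi=\sum_\alpha f_\alpha x_\bt^\alpha\in\cN_w^\tau(M)$ be basic. For large $N$, all the $f_\alpha$ converge on a common neighborhood of the compact torus $\TT_N=\{-\log|x_i|=Nw_i',\ i\in\tau\}\subseteq Y_\tau$. We say that $\phi$ \emph{has order $\sigma$} if, for some such $N$, all its determinations are Gevrey of order $\sigma$ at every point of $\TT_N$. Let $\one_\bt\in\ZZ^n$ be the indicator vector of $\bt$.

\begin{cor}\label{cor:index}
The series $\phi$ has a least order $\sigma\geq1$. If $\sigma>1$, then $\sigma=1+1/\mu_i(\one_\bt)$ for some $i$.
\end{cor}

\begin{proof}
We claim that $\phi$ has order $\sigma$ if and only if $\|p_u\|\leq C^{1+|u|}\,u_\bt!^{\,\sigma-1}$ for some $C$. This bound suffices by \eqref{eq:cone}, once $N$ is large. Conversely, suppose that $\phi$ has order $\sigma$. Then a bound $|f_\alpha|\leq C^{1+|\alpha|}\alpha!^{\sigma-1}$ holds on each compact subset of the universal cover of $\TT_N$. The coefficients of the powers of $\log x_\tau$ in $x^{-v}f_\alpha$ are obtained by interpolation from a fixed finite set of determinations, so they satisfy a bound of the same kind. The claim follows from Cauchy's inequalities.

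By \eqref{eq:factorial}, $\phi$ therefore has order $\sigma$ exactly when $(\sigma-1)\one_\bt\in\cG(\phi)$. Some order exists, because formal solutions are Gevrey at each point, $\TT_N$ is compact, and the determinations of $\phi$ span a finite dimensional space. A least order $\sigma\geq1$ exists because $\cG(\phi)$ is closed.

Suppose that $\sigma>1$ and that $s_0=1/(\sigma-1)$ is none of the $\mu_i(\one_\bt)$. By \eqref{eq:support}, $h_{\Sigma(M)}(\one_\bt,s)$ is affine near $s_0$, so the face $\Sigma(M)^{(\one_\bt,s)}$ is constant there. Hence the points $\one_\bt/s$ with $s$ near $s_0$ all lie in the same chambers. By Theorem \ref{thm:growth} i) they all belong to $\cG(\phi)$. This contradicts the minimality of $\sigma$.
\end{proof}

\begin{example}
Let $A$ have columns $(1,0)$, $(0,1)$ and $(3,-1)$, as in the last example of \cite{Fer20}, and let $\beta$ be generic. The points $a_0,\ldots,a_3$ have two triangulations. By Proposition \ref{prop:GKZ}, the vertices of $\Sigma(M_A(\beta))$ are $(3,2,2;2)$ and $(0,3,3;3)$, up to a horizontal translation. If $-3w_1+w_2+w_3<0$, there are three independent Nilsson solutions, and they converge. If $-3w_1+w_2+w_3>0$, there are two, and their Gevrey multi-orders include the chamber $\{-3\gamma_1+\gamma_2+\gamma_3\geq1\}$. Its boundary contains $(0,0,1)$, which accounts for the Gevrey order $2$ along $\{x_3=0\}$.
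\end{example}

\begin{example}
The condition in Theorem \ref{thm:Gevrey} ii) can fail in every direction. Let $M=D\cdot\exp(x_1+x_1^{-1}+x_2)$ and $\tau=\{1\}$. As in Example \ref{ex:exp}, the vertices of $\Sigma(M)$ are $(0,0;1)$, $(\pm1,0;0)$ and $(0,1;0)$. No generic vector selects the first one. So $M$ has no nonzero formal Nilsson solution, although its generator is a Gevrey solution along $\{x_2=0\}$.
\end{example}

\end{document}
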